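\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\M{{\bf M}} \def\g{{\bf g}} \def\m{{\bf m}} \def\R{{\bf R}}
\def\T{{\bf T}} \def\D{{\bf D}} \def\Q{{\bf Q}} \def\P{{\bf P}}
\def\DD{\mathcal D} \def\FF{\mathcal F} \def\MM{\mathcal M}
\def\NN{\mathcal N} \def\Sl{\mathcal S} \def\KK{\mathcal K} \def\RR{\mathcal R}
\def\RRR{\mathbb R} \def\SSS{\mathbb S}
\def\Si{\Sigma} \def\ga{\gamma} \def\Ga{\Gamma} \def\ep{\epsilon}
\def\pr{\partial} \def\les{\lesssim}
\def\Ric{\operatorname{Ric}} \def\tr{\operatorname{tr}} \def\dist{\operatorname{dist}}

\begin{document}
\title{On the radius of injectivity of null cones in an arbitrary gauge}
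\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper asks how far the light cones of a $3+1$ dimensional vacuum space-time $(\M,\g)$ stay smooth. The boundary $\NN^-(p)$ of the past of a point $p$ is generated by null geodesics. A generator drops into the interior of the past once it has passed a conjugate point or crossed another generator, and the null radius of injectivity $i_*(p)$ is the affine length up to which neither happens. Representation formulas for waves along cones are valid on this scale. For applications to the Einstein equations one wants a lower bound for $i_*$ which involves the curvature tensor $\R$ only through its $L^2$ norm.

Klainerman and Rodnianski \cite{KR} obtained the first such bound, building on their study of null hypersurfaces with finite curvature flux \cite{KR1} and its extension to cones by Wang \cite{W1}. They consider a region foliated by space-like hypersurfaces with unit normal $\T$. On one leaf they assume an $L^2$ bound for $\R$ and a non-collapsing condition. Throughout the region they assume that the lapse is bounded above and below and that the deformation tensor $\pi=\mathcal L_\T\g$ is bounded in $L^\infty$. They also assume that null geodesics issued from points outside a compact set do not cross too soon. The theorem is an ingredient of their breakdown criterion \cite{KR2}.

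The bound on $\pi$ was later weakened to a time-integrated one for special foliations, by Parlongue \cite{P1,P2} and by Wang \cite{W2}, who reached $L^1_tL^\infty_x$ in the constant mean curvature gauge. Shao \cite{Sh} included matter fields. For general Lorentzian manifolds there are estimates of Chen and LeFloch \cite{CL} and of Grant and LeFloch \cite{GL}, under pointwise curvature bounds or an assumed bound on the radius of conjugacy. All these results make assumptions on a space-time region. The bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS}, localised by Czimek \cite{C2}, uses only the initial data, and as part of its proof Szeftel \cite{S3} controls the radius of injectivity of a family of plane-like null hypersurfaces. That theorem requires the initial slice to be maximal. Chen and Wu \cite{CW} recently constructed maximal foliations near asymptotically flat slices that are not maximal, under smallness conditions on the mean curvature which involve norms of higher order.

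We show that no space-time assumption and no gauge condition is needed. Our first result (Main Theorem I) bounds $i_*$ from below at a point of an \emph{arbitrary} space-like hypersurface, in terms of three quantities measured on one ball of that hypersurface: the volume radius, the $L^2$ norm of $\R$, and the $L^q$ norm of the second fundamental form $k$, for any $q>3$. The second (Main Theorem II) deduces the theorem of \cite{KR} for any foliation with $\pi\in L^1_tL^\infty_x$, and with no assumption outside a compact set. Both exponents in the first result are optimal: it fails for $\R\in L^\kappa$ with $\kappa<2$, and for $k\in L^3$. That $L^2$ is the threshold for the curvature is asserted in \cite{KRS}; we prove it by a gravitational lens. Along the way we remove the maximality assumption from the localised bounded $L^2$ curvature theorem.

The proof does not estimate the geometry of any cone. It rests on a classical remark from the calculus of variations: a null geodesic which generates a level set of a smooth, globally defined optical function is achronal. In the space-times of \cite{KRS}, Szeftel's optical functions point in every null direction at every point. Hence all null geodesics are achronal, which excludes conjugate points and crossings at once. This settles the case of a maximal slice.

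The main difficulty is to pass to a general slice. To find a maximal hypersurface of definite size near it, one needs to know that the development has definite size, and this is what the maximal hypersurface was meant to prove. We break the circle as one does in Riemannian geometry, where integral bounds on the curvature control the harmonic radius although they do not control the radius of injectivity. We introduce the largest scale at which the data near a point embed in a well-controlled maximal foliation. Following Anderson \cite{A}, we blow up at a point where this scale is nearly smallest. The neighbouring foliations then provide a thin but wide region of space-time, and a local energy inequality shows that it is almost flat. In that region we construct a wide maximal disc, and the development of the disc contradicts the choice of scale. The results we take from \cite{KRS,S3,C1} are stated in Section 5.

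\section{Main results}

All manifolds and tensors are smooth. Let $(\Si,g,k)$ be a solution of the vacuum constraint equations on a connected $3$-manifold without boundary, not necessarily complete. Let $(\M,\g)$ be its maximal globally hyperbolic development and $\nu$ the future unit normal to $\Si$. On a space-like hypersurface we measure tensors with $\g+2\nu\otimes\nu$ and integrate against the induced volume. If $E,H$ are the electric and magnetic parts of $\R$, then $|\R|^2\simeq|E|^2+|H|^2$ and, up to sign conventions,
\begin{equation}\label{GC}
\Ric=E+k*k,\qquad \operatorname{curl}k=H,\qquad \operatorname{div}k=\nabla\tr k .
\end{equation}
We write $e$ and $\m$ for the Euclidean and Minkowski metrics.

\subsection{Main assumptions}
Fix $3<q\le\infty$ and $v>0$. We make two assumptions on a geodesic ball $B_r(x)\subset\Si$.

\smallskip
{\bf A1.} The closed ball $\overline B_r(x)$ is compact, and $|B_\rho(y)|\ge v\rho^3$ whenever $\dist(x,y)+\rho\le r$.

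\smallskip
{\bf A2.} $r^{1/2}\|\R\|_{L^2(B_r(x))}+r^{1-3/q}\|k\|_{L^q(B_r(x))}\le1$.

\subsection{Null boundaries}
Let $p\in\M$ and let $\nu$ be a future unit time-like vector at $p$; on a given hypersurface we always use its normal. For each null vector $\ell$ with $\g(\ell,\nu)=1$, let $\ga_\ell$ be the geodesic with $\ga_\ell(0)=p$ and $\dot\ga_\ell(0)=\ell$.

\begin{definition}
The null radius of injectivity $i_*(p)$ is the supremum of the numbers $s_0$ such that $(s,\ell)\mapsto\ga_\ell(s)$ is a diffeomorphism from $(0,s_0)\times\SSS^2$ onto an open subset of $\NN^-(p)$. The \emph{radius of achronality} $a_*(p)$ is the supremum of the numbers $s_0$ such that every $\ga_\ell$ is defined and achronal on $(-s_0,s_0)$.
\end{definition}

Beyond a conjugate point, or a crossing with another null geodesic from $p$, the geodesic $\ga_\ell$ lies in the time-like past of $p$ \cite[\S4.5]{HE}. Therefore $i_*(p)\ge a_*(p)$, and the same holds for future cones.

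\begin{theorem}[Main Theorem I]\label{main1}
There is $c=c(q,v)>0$ such that {\bf A1} and {\bf A2} imply
\[ i_*(x)\ge a_*(x)\ge c\,r. \]
\end{theorem}

{\bf Remark.} Suppose that $\Si$ is complete and that $|B_\rho|\ge v\rho^3$ for all balls of radius $\rho\le r_0$. Then, at every point of $\Si$,
\[ i_*\ge c(q,v)\min\Big\{r_0,\ \|\R\|_{L^2(\Si)}^{-2},\ \|k\|_{L^q(\Si)}^{-1/(1-3/q)}\Big\}. \]
The existence of the geodesics for this affine length is part of the conclusion.

\begin{theorem}[Main Theorem II]\label{main2}
Let $\MM_I=I\times\Si_0$, with metric $\g=-n^2dt^2+g_t$, be a vacuum space-time, where $I$ is an open interval and $|I|\ge1$. Let $\T$ be the future unit normal to the leaves and $\pi=\mathcal L_\T\g$. Assume that the leaf $\Si_0$ is complete, that its balls of radius $\rho\le1$ have volume at least $v\rho^3$, and that
\[ \|\R\|_{L^2(\Si_0)}\le\RR_0,\qquad N_0^{-1}\le n\le N_0,\qquad \int_I\|\pi(t)\|_{L^\infty}\,dt\le\KK_0 . \]
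Then $\MM_I$ lies in the maximal development $\M$ of $\Si_0$, and in $\M$
\[ i_*(p)\ge a_*(p)\ge c(v,\RR_0,N_0,\KK_0)>0\qquad\text{for all }p\in\MM_I . \]
\end{theorem}

{\bf Remark.} The coordinate conditions of \cite{KR} imply the volume bound, and the bound on $|I|\sup_t\|\pi(t)\|_{L^\infty}$ assumed there implies ours. If $I$ is bounded, the theorem shows that null geodesics continue for a definite affine length beyond $\MM_I$. It thus contains a breakdown criterion valid in any gauge.

The thin flat tori of \cite{KR} show that a volume assumption is necessary. The exponents in {\bf A2} cannot be lowered either.

\begin{theorem}\label{sharp}
There is $v>0$ such that, for each $\delta>0$, the following examples exist. In both, $\Si$ is complete and $|B_\rho|\ge v\rho^3$ for $\rho\le1$.
\begin{enumerate}
\item For each $1<\kappa<2$, data with $k=0$ and $\|\R\|_{L^\kappa(\Si)}\le\delta$, for which some $\ga_\ell$ issued from $\Si$ has a pair of conjugate points in $[-\delta,\delta]$.
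\item Data with $\R=0$ and $\|k\|_{L^3(\Si)}\le\delta$, for which $i_*(x)\le\delta$ at some $x\in\Si$.
\end{enumerate}
\end{theorem}

\subsection{Connection to maximal foliations}
We use two facts of causality theory. If $S$ is an acausal space-like hypersurface, its domain of dependence $\DD(S)$ is open and globally hyperbolic, with Cauchy hypersurface $S$ \cite[Ch.~14]{ON}. By geometric uniqueness \cite{CBG,Sb}, we also have:

\smallskip
{\bf U.} Every globally hyperbolic vacuum development of an open set $S\subset\Si$ embeds isometrically in $\M$, by a map fixing $S$.
\smallskip

Both $\DD(S)$ and the image in {\bf U} are causally convex. Indeed, each component of the intersection of an inextendible causal curve with such a set meets $S$, while the curve meets $S$ at most once.

Let $\Q$ be the Bel--Robinson tensor of $\R$. Given a future unit time-like vectorfield $\T$, the flux through a space-like hypersurface $S$ is
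\[ \FF(S)=\int_S\Q(\T,\T,\T,\nu). \]
If the \emph{tilt} $-\g(\nu,\T)$ is bounded on $S$, then $\FF(S)\simeq\|\R\|^2_{L^2(S)}$, with constants depending only on the bound.

\begin{definition}
Let $h>0$ and $0<\eta\le1$. An \emph{$\eta$-slab of height $h$} is a vacuum space-time $\Sl=(-h,h)\times\RRR^3$, $\g=-n^2dt^2+g_t$, with maximal leaves $\Si_t$ and future unit normal $\T$, which satisfies the following conditions.

{\bf S1.} $\frac12\le n\le2$. The metrics $g_t$ are complete and uniformly equivalent, with an unspecified constant. Their balls of radius $\rho\le h$ have volume at least $\rho^3/4$.

{\bf S2.} On each leaf, $\|\R\|_{L^2}+\|\D^2\T\|_{L^2}+\|\D\T\|_{L^6}+\|\D\T\|_{L^4}^2\le\eta h^{-1/2}$.

{\bf S3.} Every null geodesic $\ga$ is achronal, and $\g(\dot\ga,\T)$ varies along it by at most a factor $2$.

{\bf S4.} If $B$ and $S\subset\DD(B)$ are acausal space-like hypersurfaces and $B$ is precompact, then $\FF(S)\le4\FF(B)$.

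A \emph{slab} is a $1$-slab. We put $\bar\g=n^2dt^2+g_t=\g+2\T\otimes\T$.
\end{definition}

These conditions are invariant under scaling and under restriction to a smaller time interval. The first step of the proof is the following consequence of \cite{KRS,S3,C1}.

\begin{theorem}\label{slab}
There is a universal $0<h_0<1$ with the following property. For each $\eta\in(0,1]$ there is $\ep>0$ such that maximal vacuum data on the closed unit ball of $\RRR^3$ with
\[ \|g-e\|_{H^2}+\|k\|_{H^1}\le\ep \]
are a restriction of the data on the leaf $t=0$ of an $\eta$-slab of height $h_0$.
\end{theorem}

\begin{definition}
A point $x\in\Si$ is \emph{regular at scale $r$} if $\overline B_r(x)$ is compact and the data on $B_r(x)$ are induced by an embedding of this ball in a slab of height $10r$, as an acausal hypersurface of tilt at most $2$, with $t(x)=0$. We denote by $r_*(x)$ the supremum of these scales, and put $r_*(x)=0$ if there are none.
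\end{definition}

On the embedded ball we have $g\le\bar\g\le7g$ and $|t|\le4\dist(x,\cdot)$. Hence the ball is precompact in the slab, and $x$ is regular at all smaller scales. The second step is a bounded $L^2$ curvature theorem for data that need not be maximal.

\begin{theorem}\label{scale}
{\bf A1} and {\bf A2} imply $r_*(x)\ge c(q,v)\,r$.
\end{theorem}

We postpone the proof of Theorem \ref{slab} to Section 5. The next section derives Theorem \ref{scale} and Main Theorem I from it.

\section{Proof of Main Theorem I}

\subsection{Harmonic coordinates}
For $d=3$ the next lemma is the harmonic radius estimate of Anderson \cite{A}. For $d=4$ an $L^2$ bound on the curvature is critical, and we replace it by a Morrey bound. The method of proof is that of \cite{A,AC}.

\begin{lemma}\label{harm}
Let $d\in\{3,4\}$, $\frac32<\theta\le2$ and $d<\kappa<\frac{3\theta}{3-\theta}$. Let $\overline B_1(x)$ be a compact ball in a Riemannian $d$-manifold with metric $G$. Assume that $|\mathrm{Rm}|\le A+F$ on it, with $F\ge0$, and that
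\[ |B_\rho(y)|\ge A^{-1}\rho^d,\qquad \int_{B_\rho(y)}F^\theta\le A\rho^{d-3}\qquad\text{if }\dist(x,y)+\rho\le1 . \]
Then there are harmonic coordinates centred at $x$, on a closed Euclidean ball of radius $r_0$, in which $G(0)=e$, $\frac12e\le G\le2e$ and $\|G\|_{W^{1,\kappa}}\le C$. If $\theta=2$ and $\kappa\ge4$, then also $\|G\|_{H^2}\le C$. The constants $r_0,C$ depend only on $d,\theta,\kappa,A$.
\end{lemma}

\begin{proof}
Let $r_h$ be the $W^{1,\kappa}$ harmonic radius of \cite{AC}. Suppose that $\inf_y r_h(y)/(1-\dist(x,y))$ tends to zero along a sequence of manifolds. Rescale at points where the infimum is almost attained. We get pointed manifolds with $r_h=1$ at the base point, and $r_h\ge\frac12$ on balls whose radii tend to infinity. The volume bound is unchanged. Since $2\theta>3$, the curvature bounds hold with $o(1)$ in place of $A$.

In a harmonic chart,
\begin{equation}\label{ric}
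\pr_a(G^{ab}\pr_bG_{ij})=-2\Ric_{ij}+O(|\pr G|^2).
\end{equation}
After a cut-off, the Littlewood--Paley piece of $\Ric$ at frequency $\lambda\ge1$ is $O(1)$ in $L^\theta$. By the Morrey bound it is $O(\lambda^{3/\theta})$ in $L^\infty$, hence $O(\lambda^{3/\theta-3/\kappa_1})$ in $L^{\kappa_1}$. Thus $\Ric$ is bounded in $W^{-1,\kappa_1}_{loc}$ for $\theta\le\kappa_1<3\theta/(3-\theta)$. The quadratic term is bounded in $L^{\kappa/2}$, which embeds in $W^{-1,\kappa_1}$ for some $\kappa_1>\kappa$, because $\kappa>d$. The coefficients are uniformly H\"older continuous. So $G$ is bounded in $W^{1,\kappa_1}_{loc}$ and in $W^{2,\min(\theta,\kappa/2)}_{loc}$, and is therefore precompact in $W^{1,\kappa}_{loc}$.

A subsequence of the manifolds now converges strongly in $W^{1,\kappa}$ to a complete flat manifold with Euclidean volume growth, that is, to $\RRR^d$. The harmonic radius is continuous under such convergence \cite{AC}, which contradicts $r_h=1$. This bounds $r_h(x)$ from below. A linear change of coordinates and a reduction of the radius give the stated normalisation. The $H^2$ bound follows from \eqref{ric}.
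\end{proof}

We write space-time coordinates as $X=(X^0,X')$. The \emph{slope} of a hypersurface given locally by $X^0=f(X')$ is $\sup|\pr f|$.

\begin{lemma}\label{chart}
There are universal constants $r_1,C$ with the following property. Let $x$ be regular at scale $1$. Then in the slab there is a chart centred at $x$, with domain in $\DD(B_1(x))$ and range $\{|X|<r_1\}$, in which
\[ \|\g\|_{W^{1,5}}+\|\g\|_{H^2}\le C,\qquad |\g-\m|+|\T-\pr_0|\le10^{-3}, \]
and $B_1(x)$ is a graph of slope at most $9/10$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{harm} to $\bar\g$, with $d=4$, $\theta=2$, $\kappa=5$. By {\bf S1}, the closed unit $\bar\g$-ball about $x$ is compact. The curvature of $\bar\g$ is $O(|\R|+|\D^2\T|+|\D\T|^2)$, so by {\bf S2} it is bounded in $L^2$ on each leaf. A $\bar\g$-ball of radius $\rho$ about $P$ lies in $\{|t-t(P)|\le2\rho\}$, which gives the Morrey bound. For each $t$ with $|t-t(P)|<\rho/4$, this ball contains the $g_t$-ball of radius $\rho/2$ centred on the integral curve of $\T$ through $P$. This gives the volume bound.

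In the resulting chart $\bar\g$ is bounded in $W^{1,5}\cap H^2$. By {\bf S2} the same is true of $\T$, hence of $\g=\bar\g-2\T\otimes\T$. Rotate the coordinates so that $\T(x)=\pr_0$. By H\"older continuity the pointwise bounds hold on a ball $\{|X|<r\}$, with $r\le 1/2$ universal.

A plane of tilt at most $2$ has slope at most $\sqrt3/2$ relative to $\T$, hence at most $9/10$ in the chart. Since $\overline B_1(x)$ is compact, the radial segments in $\{|X'|<r/2\}$ lift to $B_1(x)$. Since $B_1(x)$ is acausal, it meets each vertical segment at most once. So it is a graph over $\{|X'|<r/2\}$. Causal curves satisfy $|dX'|\le1.01|dX^0|$. Therefore every inextendible causal curve through a point of $\{|X|<r/100\}$ crosses this graph, and we can take $r_1=r/100$.
\end{proof}

\begin{corollary}\label{cor}
There is a universal $c>0$ such that $a_*(x)\ge c\,r_*(x)$.
\end{corollary}

\begin{proof}
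By scaling, assume that $x$ is regular at scale $1$. If $\g(\ell,\nu)=1$ then $|\g(\ell,\T)|\le2+\sqrt3$. By {\bf S3}, $|\g(\dot\ga_\ell,\T)|<8$ along the geodesic in the slab. So it stays in the chart of Lemma \ref{chart} for $|s|\le r_1/20$, and it is achronal. By {\bf U}, the set $\DD(B_1(x))$ embeds in $\M$ with causally convex image, so the segment is achronal in $\M$.
\end{proof}

Main Theorem I thus follows from Theorem \ref{scale}, to which we now turn.

\subsection{Almost flat charts}
We consider a sequence of data $(\Si_j,g_j,k_j)$ with base points $x_j$ and maximal developments $\M_j$. Limits are taken as $j\to\infty$. We usually omit the index, and we pass to subsequences freely.

A sequence of space-time charts with a fixed range is called \emph{flattening} if $\pr_0$ is future directed, $\g\to\m$ in $W^{1,9/2}$, and $\g$ is bounded in $H^2$. In such charts $\g\to\m$ uniformly. On a product of an interval and a ball $B$, the fundamental theorem of calculus in $X^0$ shows that the Christoffel symbols satisfy
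\begin{equation}\label{trace}
\int_B\sup_{X^0}|\Ga|^{13/4}\,dX'\les\|\Ga\|_{L^{9/2}}^{9/4}\,\|\Ga\|_{H^1}\longrightarrow0 .
\end{equation}
For a space-like graph $X^0=f(X')$, put $e_i=\pr_i+(\pr_if)\pr_0$ and $\xi=dX^0-df$. Its first and second fundamental forms are
\begin{equation}\label{graph}
g_{il}=\g(e_i,e_l),\qquad k_{il}=\pm|\g(\xi,\xi)|^{-1/2}\big(\pr_i\pr_lf+\xi_\lambda\Ga^\lambda_{\alpha\beta}e_i^\alpha e_l^\beta\big).
\end{equation}

Let $q_0=\min(q,13/4)>3$. The blow-up argument will produce sequences with the following property.

\smallskip
{\bf H.} There are coordinates $y$ on $\Si_j$, centred at $x_j$, whose ranges exhaust $\RRR^3$. On each bounded set, $g\to e$ in $W^{1,q_0}$, $k\to0$ in $L^{q_0}$ and $\R\to0$ in $L^2$.

\begin{lemma}\label{local}
There is a universal $0<\varrho<1/10$ with the following property. Assume {\bf H}, fix $y_a\in\RRR^3$, and suppose that the point with coordinates $y_a$ is regular at scale $1$ for all $j$. Then there are flattening charts $X_a$ on open sets $U_a\subset\M$, with range $\{|X-(0,y_a)|<4\varrho\}$, such that:
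\begin{enumerate}
\item[(i)] the part $\{|y-y_a|\le3\varrho\}$ of $\Si$ lies in $U_a$, and on it $X_a-(0,y)\to0$ in $C^1$;
\item[(ii)] $\|\R\|_{L^2(S)}\to0$, uniformly over all hypersurfaces $S\subset U_a$ which are acausal in $\M$ and have slope at most $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=B_1(y_a)$. By {\bf U} we may regard the subset $\DD(B)$ of the slab as a subset of $\M$. We start from the charts of Lemma \ref{chart}. In them $\g$ converges to a limit $\g_\infty$, weakly in $W^{1,5}\cap H^2$ and, by compactness and interpolation, strongly in $W^{1,9/2}$. By {\bf S4},
\[ \|\R\|_{L^2(\Si_t\cap\DD(B))}\les\|\R\|_{L^2(B)}\to0 \]
uniformly in $t$. So $\R\to0$ in $L^2$ on the chart, and $\g_\infty$ is flat in the sense of distributions.

A flat connection on a ball with coefficients in $L^\kappa$, where $\kappa$ exceeds the dimension, has a parallel frame in $W^{1,\kappa}_{loc}$ with any prescribed value at the centre \cite{Ma}. Let $\vartheta$ be the parallel coframe of $\g_\infty$ with $\vartheta(0)=dX$. It is closed, so $\vartheta=d\Phi$ with $\Phi(0)=0$, and $\g_\infty=\Phi^*\m$. From $\pr\vartheta=\Ga*\vartheta$ we get $\Phi\in W^{2,5}\cap H^3$. By Morrey's inequality, $|d\Phi-\mathrm{Id}|\le10^{-3}$ on a ball of universal radius. Compose the charts with smooth maps, fixing $0$, which converge to $\Phi$ in $W^{2,5}\cap H^3$. The new charts are flattening on a ball of universal radius, and in them $\Si$ is a graph $X^0=f(X')$ of slope at most $0.95$.

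By \eqref{graph}, \eqref{trace} and {\bf H}, we have $\pr^2f\to0$ in $L^{q_0}$ on a smaller universal ball. Hence $f$ converges in $C^1$ to a linear function. After a Lorentz transformation of universally bounded size, we may assume that $f\to0$ in $W^{2,q_0}$. Then $g\to e$ in $W^{1,q_0}$ in the coordinates $X'$, as well as in the coordinates $y$. The transformation law of the Christoffel symbols shows that the second derivatives of $y\mapsto X'$ tend to $0$ in $L^{q_0}$. So this map converges in $C^1$ to a Euclidean motion. Composing the charts with the inverse motion gives (i), for a universal $\varrho$.

The components of $\T$ remain bounded in the final charts. Thus a hypersurface $S$ as in (ii) has bounded tilt. It is acausal in the slab, because $\DD(B)$ is causally convex there. So (ii) follows from {\bf S4}.
\end{proof}

We now fix the universal constants
\[ R=30/h_0,\qquad \Lambda=R+3,\qquad \sigma=\varrho/2, \]
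and the thin cylinder $Z=\{|X^0|<\sigma,\ |X'|<\Lambda\}$.

\begin{lemma}\label{glue}
Assume {\bf H}, and suppose that all points with $|y|\le\Lambda+1$ are regular at scale $1$. Then there are flattening charts in $\M$, whose range is a neighbourhood of $\overline Z$, such that:
\begin{enumerate}
\item[(a)] $X(x_j)\to0$, and $\Si$ contains the graph of a function which tends to $0$ in $C^1(\{|X'|\le\Lambda\})$;
\item[(b)] $\|\R\|_{L^2(S)}\to0$, uniformly over all graphs $S\subset Z$ which are acausal in $\M$ and have slope at most $1/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Diamond(z,\tau)=\{|X^0|+|X'-z|<\tau\}$. Choose finitely many $y_a$ with $|y_a|\le\Lambda+1$ such that the diamonds $\Diamond_a=\Diamond(y_a,\varrho)$ cover $\overline Z$. Take the charts $X_a$ of Lemma \ref{local}.

We first determine how these charts overlap in $\M$. In $U_a$ the metric converges uniformly to $\m$, and $\Si$ is acausal in $\M$. Together with (i), this has two consequences.

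\smallskip
(1) If $X_a(P)=(\tau,z)\in\Diamond(y_a,\frac52\varrho)$, then the set of points of $\Si$ causally related to $P$ is within Hausdorff distance $o(1)$ of $\{|y-z|\le|\tau|\}$. Unless $\tau=o(1)$, the sign of $\tau$ tells on which side of $\Si$ the point $P$ lies.

\smallskip
(2) If $V=\{|y-z|<\tau\}$ is contained in $\{|y-y_a|<2\varrho\}$, then $\DD(V)\subset U_a$, and $X_a(\DD(V))$ lies between $\Diamond(z,\tau-o(1))$ and $\Diamond(z,\tau+o(1))$. For the outer inclusion, note that $\DD(V)$ is connected and, by (1), misses the boundary of a slightly larger diamond.

\smallskip
The descriptions in (1) and (2) do not depend on the chart. By (1), $X_a-X_b\to0$ uniformly on $X_a^{-1}(\Diamond_a)\cap X_b^{-1}(\Diamond_b)$. The convex set $C_{ab}=\Diamond(y_a,2\varrho)\cap\Diamond(y_b,2\varrho)$ is a union of diamonds over balls. So by (2), the transition map $\psi=X_b\circ X_a^{-1}$ is defined on any given compact subset of $C_{ab}$ for large $j$.

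As $\psi$ is an isometry, $|\det d\psi|\to1$ and
\begin{equation}\label{trans}
\pr^2\psi=\Ga_a*\pr\psi+(\Ga_b\circ\psi)*\pr\psi*\pr\psi .
\end{equation}
Hence $w=\min(|d\psi-\mathrm{Id}|,1)$ satisfies $\pr w\to0$ in $L^{9/2}$. On $\Si$ we have $\psi\to\mathrm{id}$ and $w\to0$, by (i) and because $d\psi$ preserves the future unit normal. Morrey's inequality gives $w\to0$ uniformly on compact subsets of $C_{ab}$. By \eqref{trans} and its derivative, $\psi\to\mathrm{id}$ in $W^{2,9/2}_{loc}(C_{ab})$, and $\psi$ is bounded in $H^3_{loc}(C_{ab})$.

Choose nonnegative $\phi_a\in C_c^\infty(\Diamond_a)$ with $\sum\phi_a=1$ near $\overline Z$. Extend $\phi_a(X_a)$ by zero outside $U_a$. On the union of the sets $X_a^{-1}(\Diamond_a\cap Z')$, where $Z'$ is a small neighbourhood of $\overline Z$, define
\[ X=\sum_a\phi_a(X_a)\,X_a\Big/\sum_a\phi_a(X_a). \]
Each map $X\circ X_a^{-1}$ tends to the identity in $W^{2,9/2}$ and is bounded in $H^3$. Suppose that $X(P)=X(P')$, with $P$ in the chart $a$ and $P'$ in the chart $b$. Then $X_a(P)-X_b(P')=o(1)$, so $P'$ also lies in $U_a$, close to $P$. There $X$ is $C^1$-close to $X_a$, and so $P=P'$. Thus $X$ is a flattening chart whose range contains a fixed neighbourhood of $\overline Z$. Properties (a) and (b) follow from (i) and (ii).
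\end{proof}

\subsection{Maximal discs}

\begin{proposition}\label{disc}
Suppose that there are flattening charts in $\M_j$, with range a neighbourhood of $\overline Z$, which satisfy {\rm(a)} and {\rm(b)} of Lemma \ref{glue}. Then $x_j$ is regular at scale $2$ for large $j$.
\end{proposition}

\begin{proof}
\emph{Step 1. A causal curve of $\M$ joining two points of $Z\cap\{|X'|<\Lambda-1\}$ stays in $Z$.}
Orient the curve to the future and suppose that it leaves $Z$. Since $\sigma<1/10$, its first exit is through the top of $Z$, which lies in the time-like future of $\Si$. For the same reason its last entrance is through the bottom, which lies in the time-like past of $\Si$. This contradicts the achronality of $\Si$.

\smallskip
\emph{Step 2. Construction of a maximal graph.}
Let $\Omega=\{|X'|<\Lambda-1\}$. For $\varphi$ in a small fixed closed ball of $C^1(\overline\Omega)$, solve the linear problem
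\[ g^{il}\pr_i\pr_lf=-g^{il}\xi_\lambda\Ga^\lambda_{\alpha\beta}e_i^\alpha e_l^\beta\quad\text{in }\Omega,\qquad f|_{\pr\Omega}=0, \]
in which $g,\xi,e_i,\Ga$ are evaluated on the graph of $\varphi$. The coefficients $g^{il}$ are uniformly close to $\delta^{il}$. So the Calder\'on--Zygmund estimate and \eqref{trace} give $\|f\|_{W^{2,13/4}}\to0$, uniformly in $\varphi$. The space $W^{2,13/4}$ embeds compactly in $C^1$. For large $j$, Schauder's theorem therefore gives a fixed point of $\varphi\mapsto f$. It is smooth by elliptic regularity.

By \eqref{graph}, the graph of $f$ is maximal, and its data satisfy $g'\to e$ in $W^{1,13/4}$ and $k'\to0$ in $L^{13/4}$. By Step 1 it is acausal in $\M$. So by (b), $E$ and $H$ tend to $0$ in $L^2$ on it.

\smallskip
\emph{Step 3. The data on the graph are small in $H^2\times H^1$.}
We have $\operatorname{div}k'=0$ and $\operatorname{curl}k'=H$. For a fixed $\phi\in C_c^\infty(\Omega)$, the Euclidean div-curl estimate and the embedding $H^1\subset L^6$ give
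\[ \|\phi k'\|_{H^1}\les\|H\|_{L^2}+\|k'\|_{L^2}+\big(\|g'-e\|_{L^\infty}+\|\pr g'\|_{L^3}\big)\|\phi k'\|_{H^1}. \]
The last term can be absorbed. So $k'\to0$ in $H^1_{loc}$, and by \eqref{GC}, $\Ric(g')\to0$ in $L^2_{loc}$.

Let $z$ solve $\Delta_{g'}z=0$ on $\{|X'|<\Lambda-2\}$, with $z=X'$ on the boundary. Then $z-X'\to0$ in $W^{2,13/4}$. Thus $z$ is a harmonic chart, in which again $g'\to e$ in $W^{1,13/4}$ and $k'\to0$ in $H^1$. From \eqref{ric}, for a fixed cut-off $\phi$ in this chart,
\[ \|\phi(g'-e)\|_{H^2}\les\|\phi\Ric(g')\|_{L^2}+\|g'-e\|_{H^1}+\big(\|g'-e\|_{L^\infty}+\|\pr g'\|_{L^3}\big)\|\phi(g'-e)\|_{H^2}. \]
Hence $(g',k')\to(e,0)$ in $H^2\times H^1$ on the closure of $S=\{|z|<R\}$.

\smallskip
\emph{Step 4. A new slab.}
Apply Theorem \ref{slab} after rescaling by $R^{-1}$. We obtain $\eta_j$-slabs $\Sl$ of height $Rh_0=30$, with $\eta_j\to0$, whose leaf $t=0$ contains $S$. Let $\M'\supset\Sl$ be the maximal development of this leaf. By {\bf U}, the subset $\DD(S)$ of $\M$ embeds in $\M'$ with causally convex image.

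The cylinder $Z_0=Z\cap\{|X'|<3\}$ lies in $\DD(S)$. We claim that its image lies in the part $\{|t|\le1\}$ of $\Sl$. Otherwise some $P\in Z_0$ is joined to the leaf $t=0$ by a causal curve of length at least $1/2$: go to the leaf $t=\pm1$ and then follow $\T$. This curve lies in $\DD(S)$ and ends on $S$. By Step 1 it lies in $Z$, where every causal curve has length less than $3\sigma<1/2$. This proves the claim.

It remains to bound the tilt. On $Z_0$ let $w=\min(|\T-\pr_0|,\frac12)$, where $\T$ is the normal of the new slab and the norm is Euclidean. Where $w<\frac12$, the metric $\bar\g$ is comparable to the Euclidean one. Hence $|\pr w|\les|\D\T|_{\bar\g}+|\Ga|$, which tends to $0$ in $L^{9/2}$ by {\bf S2}. On $S$ the vector $\T$ is the normal to the graph of $f$, so $w\to0$ there. By Morrey's inequality, $\T\to\pr_0$ uniformly on $Z_0$.

By (a), the ball $\overline B_2(x_j)\subset\Si$ is compact and lies in $Z_0$, and its tilt tends to $1$. It is acausal in $\M$, hence in $\DD(S)$, hence in $\M'$ by causal convexity. The slab $\{|t-t(x_j)|<20\}$ shows that $x_j$ is regular at scale $2$.
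\end{proof}

\subsection{Proof of Theorem \ref{scale}}
We first observe that, for any given smooth data, $r_*$ has a positive lower bound on each compact subset of $\Si$. Otherwise there are points $x_j$ in such a set and scales $\lambda_j\to0$ with $x_j$ not regular at scale $2\lambda_j$. Gaussian coordinates centred at $x_j$ and rescaled by $\lambda_j^{-1}$ satisfy the hypotheses of Proposition \ref{disc}, which is a contradiction.

Now normalise $r=1$ and let $\theta=\min(2,q/2)$. By \eqref{GC} and {\bf A2}, the curvature of $g$ is bounded by $C+F$, where
\[ F=C\big(|\R|\,1_{\{|\R|>1\}}+|k|^2\,1_{\{|k|>1\}}\big),\qquad \|F\|_{L^\theta}\le C. \]
Since $3<q_0<3\theta/(3-\theta)$, Lemma \ref{harm} applies with $d=3$ and $\kappa=q_0$. It gives a chart $\{|y|\le r_0\}$ centred at $x$, in which $\frac12e\le g\le2e$ and
\begin{equation}\label{bd}
\|\pr g\|_{L^{q_0}}+\|k\|_{L^{q_0}}+\|\R\|_{L^2}\le C .
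\end{equation}
The constants $r_0,C$ depend only on $q$ and $v$.

Suppose that the theorem fails for these $q,v$. Then, along a sequence of data, the numbers
\[ \mu_j=\inf_{|y|<r_0}\frac{r_*(y)}{r_0-|y|} \]
tend to zero. They are positive by the first observation. Choose $y_j$ with $r_*(y_j)\le1.1\,\mu_j(r_0-|y_j|)$. Then
\[ r_*(y)\ge0.8\,r_*(y_j)\qquad\text{for }|y-y_j|\le(r_0-|y_j|)/10 . \]
Divide all lengths by $\lambda_j=\frac23r_*(y_j)$, which tends to $0$. Centre the coordinates at $y_j$ and change them linearly so that $g(0)=e$.

After this rescaling, $r_*=3/2$ at the base point, and $r_*>1$ on coordinate balls of radius $\gtrsim1/\mu_j$. The three norms in \eqref{bd} are multiplied by $O(\lambda_j^{1-3/q_0})$, $O(\lambda_j^{1-3/q_0})$ and $\lambda_j^{1/2}$. So {\bf H} holds. By Lemma \ref{glue} and Proposition \ref{disc}, the base point is regular at scale $2$ along a subsequence. This contradicts $r_*=3/2$. Theorem \ref{scale} and Main Theorem I are proved. \qed

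\section{Proof of Main Theorem II}

In this section $C,C_1\ge1$ denote constants depending only on $N_0$ and $\KK_0$. We begin with three standard consequences of the bound on $\pi$; compare \cite[\S\S4--5]{KR}.

First, $|\pr_tg_t|\le n|\pi|$ gives $C^{-1}g_0\le g_t\le Cg_0$. Thus every leaf is complete and is a Cauchy hypersurface of $\MM_I$, and its balls of radius $\rho\le1$ have volume at least $v\rho^3/C$. It follows that $\MM_I$ embeds in $\M$, which is the maximal development of each leaf.

Second, the current $\P=\Q(\cdot,\T,\T,\T)$ satisfies
\begin{equation}\label{div}
\D^\alpha\P_\alpha=\tfrac32\,\pi^{\alpha\beta}\Q_{\alpha\beta\T\T}.
\end{equation}
Integrate this over the causal past or future of a compact subset of $\Si_t$, as far as $\Si_0$. The lateral flux has a favourable sign, so Gronwall's inequality gives $\|\R\|_{L^2(\Si_t)}\le C\RR_0$.

Third, let $p\in\MM_I$ and $\ga=\ga_\ell$ with $\g(\ell,\T_p)=1$. The function $\mathcal E=\g(\dot\ga,\T)$ satisfies $|d\mathcal E/ds|\le\mathcal E^2|\pi|$, and $|dt/ds|=\mathcal E/n$. Hence $|d\log\mathcal E/dt|\le n|\pi|$. It follows that $C_1^{-1}\le\mathcal E\le C_1$ in $\MM_I$, and that $\ga$ meets any leaf $\Si_{t_1}$ at a parameter $s_1$ with
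\begin{equation}\label{s1}
|s_1|\le C_1|t_1-t(p)| .
\end{equation}

We cannot apply Main Theorem I on the leaf through $p$, where $k$ may be large, so we select a nearby leaf. Let $c=c(\infty,v/C)$ be the constant of that theorem. Put
\[ \eta=\frac{c}{4C_1^2},\qquad \delta=\min\Big\{\tfrac14,\ 2\eta,\ 2\eta\,(2C\RR_0)^{-2}\Big\}. \]
The interval $I$ extends a distance at least $1/2$ on one side of $t(p)$. On that side there is a time $t_1$ such that $\tau=|t_1-t(p)|$ satisfies
\[ \delta e^{-2\KK_0/\eta}\le\tau\le\delta,\qquad \|k(t_1)\|_{L^\infty}\le\eta/\tau . \]
Otherwise $\int_I\|\pi\|_{L^\infty}dt\ge\eta\int d\tau/\tau=2\KK_0$, and we may assume $\KK_0>0$.

With $r=\tau/(2\eta)$ and $q=\infty$, assumptions {\bf A1} and {\bf A2} hold at every point of $\Si_{t_1}$. Apply Main Theorem I at $\ga(s_1)$. It shows that $\ga$ is defined and achronal in $\M$ on the interval
\[ |s-s_1|<cr/C_1=2C_1\tau . \]
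By \eqref{s1} this interval contains $(-\tau,\tau)$. As $\tau$ does not depend on $\ell$, we conclude that $a_*(p)\ge\delta e^{-2\KK_0/\eta}$. \qed

\section{Radius of achronality in a maximal foliation}

It remains to prove Theorem \ref{slab}.

\subsection{The bounded $L^2$ curvature theorem}
We use the following two results.

\begin{theorem}[Czimek \cite{C1}; see also \cite{C2}]\label{ext}
For small $\ep$, smooth maximal vacuum data on the closed unit ball with $\|g-e\|_{H^2}+\|k\|_{H^1}\le\ep$ extend to smooth, asymptotically flat, maximal vacuum data on $\RRR^3$. The extension satisfies the hypotheses of Theorem \ref{krs} with $C\ep$ in place of $\ep$, for a universal $C$.
\end{theorem}

\begin{theorem}[Klainerman--Rodnianski--Szeftel \cite{KRS}, Szeftel \cite{S3}]\label{krs}
Consider smooth, asymptotically flat, maximal vacuum data on $\RRR^3$ with
\[ \|\Ric\|_{L^2}+\|k\|_{L^2}+\|\nabla k\|_{L^2}\le\ep \]
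and volume radius at least $1/2$ on scales $\le1$. If $\ep$ is less than a universal constant, the development contains a smooth foliation $(\Si_t)_{0\le t\le1}$ by asymptotically flat maximal hypersurfaces, with lapse tending to $1$ at infinity, which has the following properties.
\begin{enumerate}
\item[(a)] Each leaf has volume radius at least $1/4$ on scales $\le1$, and on it
\[ \|\R\|_{L^2}+\|\D\T\|_{L^2\cap L^6}+\|\D^2\T\|_{L^2}+\|n-1\|_{L^\infty}+\|\nabla n\|_{L^\infty}\les\ep . \]
\item[(b)] For each $\omega\in\SSS^2$ there is a smooth solution $u_\omega$ of the eikonal equation on the whole region $0\le t\le1$. Writing $-\D u_\omega=b_\omega^{-1}(\T+N_\omega)$, with $N_\omega$ a unit vector tangent to the leaves, we have at every point
\[ |b_\omega-1|\les\ep,\qquad |N_\omega-N_{\omega'}|\simeq|\omega-\omega'| . \]
\item[(c)] The second fundamental form is a superposition of transverse plane waves, up to a more regular term:
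\[ k=k^0+\int a^\alpha F_\alpha(u_\alpha)\,d\mu(\alpha),\qquad \|k^0\|_{L^2_tL^\infty_x}+\int\|F_\alpha\|_{L^2(\RRR)}\,d\mu(\alpha)\les\ep . \]
Here $\mu$ is a measure on a parameter space. Each $u_\alpha$ is a smooth solution of the eikonal equation on a region $t_\alpha\le t\le1$, with $|\nabla u_\alpha|\simeq1$. The $2$-tensor $a^\alpha$ is tangent to the leaves, vanishes for $t<t_\alpha$, and satisfies $|a^\alpha|\les1$ and $a^\alpha_{il}\nabla^iu_\alpha=0$.
\end{enumerate}
\end{theorem}

Part (a) is the small data theorem of \cite{KRS}, together with the bounds obtained there for the lapse and for the connection; the components of $\D\T$ are $k$ and $n^{-1}\nabla n$. Part (b) is proved in \cite{S3}, and the estimates are listed in \cite[\S2, Assumptions 1 and 2]{S4}.

Part (c) is the form in which $k$ enters the proof of the trilinear estimate of \cite{KRS}. It is not displayed there as a single statement, so we recall how it is assembled. In the Coulomb frame $e_1,e_2,e_3$ of that paper, the decomposition $A=\operatorname{curl}B+E$ of the connection gives
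\[ k_{il}=\epsilon_{imn}\,e_m(B_{nl})+k^0_{il},\qquad \|k^0\|_{L^2_tL^\infty_x}\les\ep . \]
Each scalar $B_{nl}$ has Cauchy data of size $O(\ep)$ in $\dot H^2\times\dot H^1$, and $\|\nabla\Box_\g B_{nl}\|_{L^2}\les\ep$. The representation formula of \cite{KRS} writes such a scalar as a series of half waves
\[ \int_{\SSS^2}\int_0^\infty e^{i\lambda u_\omega}f(\lambda\omega)\lambda^2\,d\lambda\,d\omega \]
and of Duhamel integrals of half waves. The phases are optical functions as in (b), initialised on the leaves $\Si_{t_\alpha}$. The norms $\|\lambda^2f\|_{L^2(\RRR^3)}$ sum and integrate to $O(\ep)$. Differentiating a half wave produces the tensor $\epsilon_{imn}e_m(u_\omega)$, which is orthogonal to $\nabla u_\omega$ in the index $i$, and the profile $F(u)=i\int e^{i\lambda u}f(\lambda\omega)\lambda^3d\lambda$. By Plancherel's theorem $\int_{\SSS^2}\|F\|_{L^2}\,d\omega\les\|\lambda^2f\|_{L^2(\RRR^3)}$, which is (c).

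\subsection{Achronality}

\begin{lemma}\label{achr}
The space-time of Theorem \ref{krs} satisfies {\bf S3}.
\end{lemma}

\begin{proof}
Let $\ga$ be a null geodesic and $P$ a point on it. By (b), the map $\omega\mapsto N_\omega(P)$ is a continuous injection of one $2$-sphere into another. By invariance of domain it is onto. So $\dot\ga$ is proportional to $\D u_\omega$ at $P$, for some $\omega$.

The vectorfield $\D u_\omega$ is geodesic. Hence $\dot\ga$ is a constant multiple of it along all of $\ga$, and $u_\omega$ is constant on $\ga$. But $u_\omega$ is strictly increasing along every future time-like curve, since $-\D u_\omega$ is a nonzero future null vector. Thus $\ga$ is achronal. Finally, $\g(\dot\ga,\T)$ is a constant multiple of $b_\omega^{-1}=1+O(\ep)$.
\end{proof}

\subsection{Curvature flux}
The next lemma localises the energy estimate of \cite{KRS}. The estimate of the error term is their trilinear argument; a localisation for a different purpose appears in the work of Czimek and Graf \cite{CG}. The use of Lipschitz causal boundaries follows \cite{KR}.

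\begin{lemma}\label{flux}
For small $\ep$, the space-time of Theorem \ref{krs} satisfies {\bf S4}.
\end{lemma}

\begin{proof}
We define the flux $\FF$ through an achronal Lipschitz hypersurface by integrating ${}^\star\P$. By the positivity properties of $\Q$ its density is nonnegative, for the appropriate orientation. Let $\Omega=\DD(B)$, which is precompact. Put
\[ Y=\sup_{\mathcal H}\FF(\mathcal H\cap\Omega), \]
where the supremum is over all smooth achronal hypersurfaces $\mathcal H$.

Let $K$ be a compact subset of $\mathcal H\cap\DD^+(B)$. The compact set $J^-(K)\cap J^+(B)\subset\Omega$ is bounded by a part of $B$ and a part of the achronal Lipschitz hypersurface $\pr J^-(K)$. The latter contains $K$, since $K$ is achronal. Apply the divergence theorem on this set, and argue in the same way in $\DD^-(B)$. We obtain
\begin{equation}\label{Y}
Y\le2\FF(B)+2\int_\Omega|\D^\alpha\P_\alpha| .
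\end{equation}
In particular $Y$ is finite. The leaves are achronal, so $\|\R\|^2_{L^2(\Si_t\cap\Omega)}\les Y$.

By \eqref{div}, we have $|\D^\alpha\P_\alpha|\les|k^{il}\Q_{il\T\T}|+|\nabla n|\,|\R|^2$. Insert the decomposition (c). The terms containing $\nabla n$ and $k^0$ contribute $O(\ep Y)$.

Consider one plane wave $aF(u)$. Let $L=\T+N$ be the null generator of the level sets $\mathcal H_u$, and use the null decomposition $\alpha,\beta,\rho,\sigma,\underline\beta,\underline\alpha$ of $\R$ relative to $L$ and $\T-N$. The flux density through $\mathcal H_u$ is
\[ \Q(\T,\T,\T,L)\simeq|\R|_L^2:=|\alpha|^2+|\beta|^2+\rho^2+\sigma^2+|\underline\beta|^2 . \]
The part of $\Q$ which is quadratic in the missing component $\underline\alpha$ is a multiple of $L\otimes L\otimes L\otimes L$. Its contraction with $a$ vanishes, because $a_{il}N^i=0$. Therefore
\[ |a^{il}\Q_{il\T\T}|\les|\R|\,|\R|_L . \]
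The hypersurfaces $\mathcal H_u$ are achronal, by the argument of Lemma \ref{achr}. By the Cauchy--Schwarz inequality and the coarea formula,
\begin{align*}
\int_\Omega|a^{il}\Q_{il\T\T}|\,|F(u)|
&\les\|\R\|_{L^2(\Omega)}\Big(\int|F(u)|^2\,\FF(\mathcal H_u\cap\Omega)\,du\Big)^{1/2}\\
&\les Y\,\|F\|_{L^2(\RRR)} .
\end{align*}
Integrating against $\mu$, we find that \eqref{Y} becomes $Y\le2\FF(B)+C\ep Y$. Hence $Y\le4\FF(B)$ for small $\ep$.
\end{proof}

\subsection{Proof of Theorem \ref{slab}}
Extend the data by Theorem \ref{ext}, and apply Theorem \ref{krs} to the future and to the past. This gives a maximal foliation for $|t|\le1$ on which (a) holds. The optical functions of the two halves need not match, so we restart from an earlier leaf.

By (a) and \eqref{GC}, every leaf satisfies $\|\Ric\|_{L^2}\les\ep$ and has volume radius at least $1/4$. By Lemma \ref{harm} with $d=3$, there is a universal $h_0<1/4$ such that all balls of radius at most $4h_0$ in the leaves have nearly Euclidean volume. After lengths are divided by $4h_0$, the leaf $t=-2h_0$ therefore satisfies the hypotheses of Theorem \ref{krs}, with $C\ep$ in place of $\ep$. Thus Lemmas \ref{achr} and \ref{flux} apply to the region $|t|\le2h_0$, and give {\bf S3} and {\bf S4} on $|t|<h_0$.

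Conditions {\bf S1} and {\bf S2} follow from (a) if $\ep$ is small in terms of $\eta$. The metrics $g_t$ are uniformly equivalent because $k$ is bounded on the smooth, asymptotically flat region $|t|\le1$. \qed

\section{Optimality}

We now prove Theorem \ref{sharp}.

\subsection{The exponent of the curvature}
Let $w\ne0$ be a smooth, compactly supported, trace free and divergence free symmetric tensor on $\RRR^3$. The linearised Cotton tensor of a generic compactly supported symmetric tensor is an example. For small $\ep$, the scalar curvature $R_\ep$ of $e+\ep w$ is compactly supported and is $O(\ep^2)$ with all its derivatives. Solve $8\Delta_{e+\ep w}\varphi=R_\ep\varphi$ with $\varphi\to1$ at infinity. Then $\pr^m(\varphi-1)=O(\ep^2\langle x\rangle^{-1-m})$.

The metric $g=\varphi^4(e+\ep w)$ is scalar flat and uniformly close to $e$. So $(g,0)$ are vacuum data, with $H=0$ and
\[ E=\Ric=-\tfrac\ep2\Delta w+O(\ep^2\langle x\rangle^{-3}). \]
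Thus $\|\R\|_{L^\kappa}\les\ep$ for $\kappa>1$. For small $\ep$ the development is geodesically complete \cite{CK}.

Choose a point $x$ and a unit vector $N$ such that the restriction of $\Delta w(x)$ to $N^\perp$ has nonzero trace free part. This is possible because $\Delta w$ is trace free and not identically zero. Let $\ga=\ga_\ell$ with $\ell=-\nu+N$, normalising $N$ with respect to $g$. In a parallel frame, the Jacobi equation transverse to $\ga$ is $J''=-\alpha J$. The symmetric $2\times2$ matrix $\alpha(s)$ is trace free by the vacuum equations. Up to sign, $\alpha(0)$ is twice the trace free part of $E|_{N^\perp}$, so $|\alpha(0)|\simeq\ep$. Classical local existence theory gives $|\alpha'(s)|\les\ep$ on a fixed interval about $0$. Hence there is $s_1>0$, independent of $\ep$, such that
\[ \alpha(s)\cdot\alpha(0)\ge\tfrac12|\alpha(0)|^2,\qquad |\alpha(s)|\le2|\alpha(0)|\qquad\text{for }|s|\le s_1 . \]

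We now use a quantitative form of the index form argument familiar from the singularity theorems \cite[\S4.4]{HE}. Fix a nonzero $\chi\ge0$ in $C_c^\infty(-s_1,s_1)$. For $L>2s_1$ let $\phi$ be the piecewise linear function which equals $1$ on $[-L/2,L/2]$ and vanishes at $\pm L$. Consider the matrix $V=\phi\,\mathrm{Id}+\mu\chi\,\alpha(0)$, where $\mu>0$. Since $\tr\alpha=0$, the curvature outside $[-s_1,s_1]$ does not contribute to the sum of the index forms of the two columns of $V$. That sum is
\[ \int_{-L}^L\big(|V'|^2-\tr(V\alpha V)\big)\,ds\le\frac8L+(C\mu^2-c\mu)\,|\alpha(0)|^2 , \]
with $c,C>0$ independent of $\ep$, $\mu$ and $L$. Take $\mu=c/(2C)$, and let $L$ be a large multiple of $\ep^{-2}$. The sum is then negative, so $\ga$ has a pair of conjugate points in $[-L,L]$.

Finally, multiply all lengths by $\lambda=\delta/L\simeq\delta\ep^2$. The conjugate points now lie in $[-\delta,\delta]$, the volume bound holds at all scales, and
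\[ \|\R\|_{L^\kappa}\les\ep\lambda^{3/\kappa-2}\simeq\delta^{3/\kappa-2}\ep^{6/\kappa-3}. \]
For $\kappa<2$ this tends to $0$ with $\ep$, which proves (1). For $\kappa=2$ the same examples have $a_*(x)\les\|\R\|_{L^2}^{-2}$, matching the lower bound of Main Theorem I.

\subsection{The exponent of the second fundamental form}
Let $\chi\in C_c^\infty(\{|x|<1\})$ equal $1$ for $|x|\le1/2$. Consider a ball $\{x^0=0,\ |x|<r\}$ in some inertial frame of Minkowski space, and replace it by the graph $x^0=\beta x^1\chi(x/r)$, with $\beta$ small. This operation has three effects.
\begin{itemize}
\item It adds $O(\beta^3)$ to $\int|k|^3$, independently of $r$.
\item It changes the induced metric by a factor $1+O(\beta^2)$.
\item The new hypersurface contains a flat ball of radius $r/4$ about the origin, boosted in the $x^1$ direction with rapidity at least $\beta$.
\end{itemize}
Start with $\{x^0=0\}$ and $r=1$. Perform the operation $m$ times with $\beta=m^{-1/2}$, each time on the flat ball just produced. The resulting hypersurface coincides with $\{x^0=0\}$ for $|x|\ge1$. It is bi-Lipschitz to $\RRR^3$ uniformly in $m$, because $m\beta^2=1$. Moreover $\|k\|_{L^3}^3\les m^{-1/2}$, while the normal $\nu$ at the origin has rapidity $\psi\ge m^{1/2}$.

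Identify opposite faces of the cube $[-5,5]^3$. We obtain a Cauchy hypersurface of the flat space-time $\RRR\times\mathbb T^3$, with a volume bound independent of $m$. The null vector $\ell=-e^\psi(\pr_0+\pr_1)$ at the origin satisfies $\g(\ell,\nu)=1$. The geodesic $\ga_\ell$ leaves the boundary of the past of the origin at $s=5e^{-\psi}$, when it has gone half way round the torus. So $i_*\le5e^{-\sqrt m}$ at the origin, and (2) follows for large $m$. \qed

\end{document}
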